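# Optimal Polynomial-Time Rates in Single Index Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider single index regression with an unknown smooth link, which need not be monotone, and an unknown covariate distribution. Least squares attains the one-dimensional rate $n^{-2s/(2s+1)}$ in squared error, but it requires a non-convex search. We determine the best rate exponent attainable in time polynomial in the sample size and the dimension, assuming that learning with errors is hard. For a link with smoothness $s\ge1$ and $\kappa$ turning points, the exponent is $\min\{1/2,\,s/(s+\kappa)\}$. If the index has a bounded density, it is $\min\{1/2,\,(2s+1)/(2s+2\kappa+2)\}$. One estimator attains all of these exponents without tuning. Its analysis is unconditional and allows for misspecification.

## 1. Introduction

Suppose that we wish to estimate $f_0(x)=\mathbb E(Y\mid X=x)$ from $n$ independent copies of $(X,Y)\in\mathbb R^d\times\mathbb R$. If we know only that $f_0$ has $s$ derivatives, the best rate in squared error is $n^{-2s/(2s+d)}$ [22]. A standard remedy is the single index model
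$$Y=m_0(\theta_0^\top X)+\epsilon,\qquad \mathbb E(\epsilon\mid X)=0,$$
in which the rate improves to $n^{-2s/(2s+1)}$ [8]. Kuchibhotla and Patra [16] obtain the rate $n^{-4/5}$ by minimizing
$$\frac1n\sum_{i=1}^n\{Y_i-m(\theta^\top X_i)\}^2+\lambda^2J^2(m),\qquad J^2(m)=\int (m'')^2 .$$
They need neither a monotone link nor a symmetric design. However, the criterion is not convex in $\theta$, and a grid search takes time $n^{O(d)}$. How much of the improvement is available to an estimator that runs in time polynomial in both $n$ and $d$?

Earlier work on this question is mainly of three kinds.

- For *monotone* links, the Isotron and its descendants have polynomial rates under arbitrary bounded designs [10, 13, 14, 15]. For general Lipschitz links, polynomial approximation has a cost exponential in the inverse accuracy [20].
- For *Gaussian* designs and a fixed link, the dependence on $d$ is described by the generative exponent, with lower bounds for restricted classes of algorithms [3].
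- For *rapidly oscillating* links, lattice assumptions rule out polynomial-time learning [11, 21].

None of these results identifies the optimal rate in $n$. In this paper we find it, allowing a factor polynomial in $d$ in the risk. The rate depends on the number $\kappa$ of turning points of the link, although the statistical rate does not.

| Design | Best polynomial-time exponent |
|---|---|
| arbitrary | $\min\{1/2,\ s/(s+\kappa)\}$ |
| index with bounded density | $\min\{1/2,\ (2s+1)/(2s+2\kappa+2)\}$ |
| Gaussian, $\kappa\ge1$ | at least the previous line, at most $(2s+1)/(2s+2\kappa)$ |

Under an arbitrary design, therefore, the model behaves computationally like nonparametric regression in dimension $2\max(s,\kappa)$. Once $\kappa$ exceeds $s$, each turning point costs two dimensions. For the class $\{J(m)\le1\}$ of [16], the exponent $4/5$ becomes $\min\{1/2,\,3/(2\kappa+3)\}$.

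Our estimator is a calibrated sequential forecaster. Its ingredients are known: two-point randomization [7], defensive forecasting [24], and online regression within ranges of the forecast [9, 12, 18]. Testing residuals against $\theta^\top x-m^{-1}(v)$, where $v$ is the forecast, is the basis of the monotone theory [13, 15]. The new part of the upper bound is a pair of inequalities, Lemmas 2 and 3, that convert calibration against polynomials into the sharp rate.

The lower bound uses the Gaussian lifting of [2, 11]. It also uses rejection sampling, mixtures of periods and polynomial features, as in [5, 6]. Those constructions place signal on a growing number of parallel slabs. We must confine it to one slab, since the link may turn only $\kappa$ times. Statistical query evidence for a barrier like our exponent $1/2$, for biased halfspaces, appears in [4].

Section 2 defines the estimator and Section 3 bounds its risk. Section 4 proves the lower bounds and states the main result, Theorem 4. Section 5 lists what remains open. The lemmas are proved in Appendices A and B.

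## 2. Preliminaries

Throughout, $n\ge3$, $|X|\le1$ and $Y\in[0,1]$. We write $\|\cdot\|$ for the $L_2(P_X)$ norm and $(m\circ\theta)(x)=m(\theta^\top x)$. The notation $a\lesssim b$ means $a\le Cb$ with $C$ depending only on $s$ and $\kappa$.

A *polynomial-time estimator* is a randomized algorithm that takes the sample and a point $x$ and returns $\hat f(x)\in[0,1]$ in time polynomial in $n$ and $d$. The random seed is shared across values of $x$. Real inputs are read to polynomially many bits. As is customary, we ignore the exponentially small errors made in sampling continuous distributions to that precision.

Let $\mathcal V=\{0,1/n,\dots,1\}$. An *expert* is a triple $\alpha=(I,k,\lambda)$, where $I$ is a set of consecutive points of $\mathcal V$, $k\in\{1,\dots,n\}$ and $\lambda\in\{1,n\}$. There are at most $6n^3$ experts. Set $W_{\alpha,1}=1$, and carry out the following for $i=1,\dots,n$.

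1. For each expert and any point $x$, fit a kernel ridge regression with kernel $(1+x_1^\top x_2)^k$ and penalty $\lambda$. The data are the pairs $(X_j,Y_j-V_j)$ with $j<i$ and $V_j\in I$, together with the pair $(x,0)$. Let $g_{\alpha,i}(x)$ be the fitted value at $x$, truncated to $[-1,1]$.

2. Put $G_i(v,x)=\sum_{\alpha:\,v\in I}W_{\alpha,i}\,g_{\alpha,i}(x)$ and define a law $q_i(\cdot\mid x)$ on $\mathcal V$ as follows. If $G_i(0,x)\le0$, it is the point mass at $0$. Otherwise, if $G_i(1,x)\ge0$, it is the point mass at $1$. Otherwise take the first $v$ with $G_i(v,x)>0\ge G_i(v+1/n,x)$, and split the mass between these two points so that $G_i(\cdot,x)$ has mean zero.

3. Draw $V_i\sim q_i(\cdot\mid X_i)$ and set
$$W_{\alpha,i+1}=W_{\alpha,i}\big\{1+\tfrac12\mathbf 1(V_i\in I)\,(Y_i-V_i)\,g_{\alpha,i}(X_i)\big\}.$$

The estimator is
$$\hat f(x)=\frac1n\sum_{i=1}^n\sum_{v\in\mathcal V}v\,q_i(v\mid x).$$

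**Theorem 1.** *For rational data, $\hat f(x)$ can be computed in time bounded by a fixed polynomial in the length of the input.*

*Proof.* Each $g_{\alpha,i}(x)$ requires one linear system of order at most $n$. Its entries are kernel values and the numbers $Y_j-V_j$, all of polynomial length. Each weight is a product of at most $n$ factors formed from such solutions. ∎

## 3. Analysis of the estimator

We compare $\hat f$ with a function $m\circ\theta$, where $|\theta|=1$ and $m:[-1,1]\to[0,1]$. Let $s\ge1$, $\bar s=\lceil s\rceil-1$, $\omega\in[0,1]$ and $L,H\ge1$.

**(A1)** The derivatives of $m$ of orders $1,\dots,\bar s$ are bounded by $L$, and $|m^{(\bar s)}(t)-m^{(\bar s)}(t')|\le L|t-t'|^{s-\bar s}$.

**(A2)** There are points $-1=\tau_0<\tau_1<\dots<\tau_{\kappa+1}=1$ such that $m$ is monotone on each $[\tau_{i-1},\tau_i]$.

**(A3)** $\mathbb P(|\theta^\top X-t|\le w)\le Hw^\omega$ for all $t$ and all $w>0$.

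Assumption (A2) says that $m$ has at most $\kappa$ turning points. It covers monotone links when $\kappa=0$ and unimodal links when $\kappa=1$, and flat stretches are allowed. Assumption (A3) is empty when $\omega=0$. When $\omega=1$, it asks for a bounded density of the index. For integers $j\ge0$ define
$$\rho_j=\min\Big\{\frac12,\ \frac{2s+\omega}{2(s+j+\omega)}\Big\}.$$
Note that $\rho_j=1/2$ exactly when $j\le s$.

**Theorem 2.** *Let $(m,\theta)$ satisfy (A1)–(A3), and put $\delta=\|f_0-m\circ\theta\|$. Then*
$$\mathbb E\|\hat f-m\circ\theta\|^2\lesssim L^2H\,\min\Big\{\Big(\delta^2+\frac{\log n}{n}\Big)^{\rho_{\kappa+1}},\ \Big[\Big(\delta^2+\frac{d^{\kappa+1}\log n}{n}\Big)\log^2n\Big]^{\rho_\kappa}\Big\}.$$

The second bound has the optimal exponent. The first is weaker by one turning point, but does not involve $d$. The estimator uses none of $s,\kappa,\omega,L,H,\delta$.

We prove the theorem through three lemmas. We may assume $n\ge\kappa+1$. We may also assume that no $m(\tau_i)$ lies in $\mathcal V$. Otherwise add to $m$ a suitable constant in $(0,1/n)$, which changes $\delta$ and the error by at most $1/n$.

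Put $r(t,v)=m(t)-v$, so that $|r|\le2$. Let $\nu$ be the average over $i$ of the laws of $(\theta^\top X_i,V_i)$. For an interval $I$, write $\int_I$ for integration over $\{v\in I\}$, and $\|p\|_I^2=\int_Ip^2\,d\nu$. Supremum norms in this section are taken over $[-1,1]$.

**Lemma 1.** *We have $\mathbb E\|\hat f-m\circ\theta\|^2\le\int r^2d\nu$. Moreover, for every interval $I$ and every polynomial $p(t)$ of degree at most $\kappa+1$,*
$$\Big|\int_I r\,p\,d\nu\Big|\lesssim\eta\,\big(\|p\|_I+\zeta\|p\|_\infty\big).\tag{1}$$
*This holds both for $\eta^2=\delta^2+n^{-1}\log n$, $\zeta=1$ and for $\eta^2=\delta^2+n^{-1}d^{\kappa+1}\log n$, $\zeta=n^{-1/2}$.*

Say that the $i$th piece *crosses* the level $v$ if $v$ lies strictly between $m(\tau_{i-1})$ and $m(\tau_i)$. The smallest zero of $r(\cdot,v)$ in that piece is then called a *crossing point*. Let $\Pi_j(t,v)$ be the product of the distances from $t$ to the $j$ nearest crossing points, or to all of them if there are fewer than $j$. An empty product equals one.

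**Lemma 2.** *Suppose that (1) holds with $\eta,\zeta\le1$.*

*(a) We have $\int|r|\,\Pi_{\kappa+1}\,d\nu\lesssim\eta$.*

*(b) If also $\kappa\ge1$ and $\zeta\le\eta$, then $\int|r|\,\Pi_\kappa\,d\nu\lesssim\eta\log(e/\eta)$.*

**Lemma 3.** *If $1\le j\le\kappa+1$ and $\int|r|\,\Pi_j\,d\nu\lesssim\varepsilon$, then $\int r^2d\nu\lesssim L^2H\varepsilon^{2\rho_j}$.*

*Proof of Theorem 2.* Each bound is trivial if the corresponding $\eta$ exceeds one. The first choice in Lemma 1, with Lemma 2(a) and Lemma 3, gives the first bound. For $\kappa\ge1$, the second choice, with Lemma 2(b) and Lemma 3, gives the second. For $\kappa=0$, the second bound follows from the first because $\rho_1=\rho_0$. ∎

**Remark 1.** Real data may first be rounded towards zero, with error at most $1/n$. This increases $\delta$ by at most $2L/n$. It preserves (A3), with $2H$ in place of $H$, for $w\ge1/n$, and no smaller $w$ is used in the proof. So for fixed $L$ the theorem holds for a polynomial-time estimator. Sub-Gaussian errors, as in [16], are handled by truncating $Y$ at a multiple of $\sqrt{\log n}$ and rescaling. The bias is absorbed in $\delta$, and the bound changes by logarithmic factors.

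## 4. Computational lower bounds

Let $\mathcal P_d$ be the set of laws with $f_0=m\circ\theta$ for some $(m,\theta)$ satisfying (A1)–(A3), with $L=1$ and $H=d$. We let $H$ grow because even the uniform law on the unit ball has an index density of order $\sqrt d$. Call an exponent $\varrho$ *attainable* if some polynomial-time estimator satisfies, for some constants $C$ and $A$,
$$\sup_{\mathcal P_d}\mathbb E\|\hat f-f_0\|^2\le Cd^An^{-\varrho}\qquad\text{for all }n,d.$$

Without the restriction on time, $2s/(2s+1)$ could be achieved. Indeed, the regression functions have sup-norm entropy of order $\varepsilon^{-1/s}+d\log(1/\varepsilon)$. Least squares over a net therefore has risk of order $n^{-2s/(2s+1)}+d\log n/n$.

We use the following form of the learning with errors (LWE) assumption.

**(B1)** Fix any $\gamma>0$. Consider i.i.d. pairs $(A,B)\in[0,1)^\ell\times[0,1)$ with $A$ uniform. In the *null* case, $B$ is uniform and independent of $A$. In the *planted* case, $B=A^\top S+e \bmod 1$, where $e\sim N(0,\ell^{-2\gamma})$ and $S$ is drawn once, uniformly from $\{\pm1\}^\ell$. No randomized algorithm running in time polynomial in $\ell$ identifies the case with error probability tending to zero.

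Assumption (B1) follows from the polynomial-time hardness of Regev's LWE problem [19] with polynomial moduli, by the reductions of [11, 17]. The same formulation, with subexponential hardness, is used in [6].

**Theorem 3.** *Assume (B1).*

*(a) No exponent larger than $\rho_\kappa$ is attainable. When $s=3/2$, this remains true if the links are also required to satisfy $J(m)\le1$.*

*(b) Let $\kappa\ge1$, and let $X$ have the law $N(0,\mathbb I_d/(4d))$ conditioned on $|X|\le1$. For links satisfying (A1) and (A2) with $L=1$, no exponent larger than $(2s+1)/(2s+2\kappa)$ is attainable.*

*Both statements hold already for binary responses.*

**Theorem 4.** *Assume (B1). For every $s\ge1$, $\kappa\ge0$ and $\omega\in[0,1]$, the supremum of the attainable exponents is*
$$\min\Big\{\frac12,\ \frac{2s+\omega}{2(s+\kappa+\omega)}\Big\}.$$
*If (A1) is replaced by $J(m)\le1$, the same formula holds with $s=3/2$. If (A2) is dropped, no positive exponent is attainable.*

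*Proof.* Combine Theorem 2, Remark 1 and Theorem 3(a). By the Cauchy–Schwarz inequality, a link with values in $[0,1]$ and $J(m)\le1$ satisfies (A1) with $s=3/2$ and $L=2$. For the last statement, let $\kappa\to\infty$. ∎

### 4.1. Proof of Theorem 3

Let $\rho<1$ be the exponent in the statement being proved, and suppose that some $\varrho>\rho$ is attainable. We construct an algorithm that contradicts (B1).

Put $n=\ell^N$, where the integer $N\ge5$ is chosen in Step 5, and let $\ell\to\infty$. The exponent in $\ell^{O(1)}$ depends only on $s$ and $\kappa$. A quantity called *polynomial* may have an exponent that depends on $N$, but not on $\gamma$.

**Step 1: a sampler.** Fix a $C^\infty$ probability density $\pi$ supported on $[1,2]$ and positive on $(1,2)$. For each pair $(A,B)$, draw a period $\xi$ with $\ell\xi\sim\pi$. Then draw $Z$ from $N(0,\mathbb I_\ell)$ conditioned on $Z/(\xi\sqrt\ell)\equiv A\pmod 1$. This amounts to sampling $\ell$ one-dimensional discrete Gaussians.

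Before conditioning, each coordinate of $Z/(\xi\sqrt\ell)$ has standard deviation at least $\sqrt\ell/2$. By Poisson summation, this vector is uniform modulo one up to an error $e^{-c\ell}$ in total variation. Up to that error, therefore, $Z$ is standard normal and independent of $\xi$. In the null case, $B$ is uniform and independent of $(Z,\xi)$. In the planted case,
$$B\equiv U/\xi+e\pmod 1,\qquad U=u^\top Z,\quad u=S/\sqrt\ell .$$

In Steps 3 and 4 we choose a $1$-periodic function $\beta$ with values in $[0,1]$, and functions $G\ge0$ and $\Delta$ supported in $\{|t|\le1/(40\ell)\}$. Write $F^\xi(t)=\sum_{j\in\mathbb Z}F(t-j\xi)$. For $y\in\{0,1\}$ put
$$\Psi_y=\tfrac12\{\beta(B)+G^\xi(\xi B)\}+(y-\tfrac12)\,\Delta^\xi(\xi B).$$
In our constructions $0\le\Psi_y\le K$ for a polynomial $K$, and $\Psi_y$ has a polynomial Lipschitz constant in $B$. If $|Z|^2\le4\ell$, output $(Z,y)$ with probability $\Psi_y/(2K)$, for $y=0,1$. In all other cases output nothing.

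In both the null and the planted case we will have $\mathbb E\beta(B)\gtrsim1$; see Lemma 4. So polynomially many pairs yield $n+2n^3$ outputs, with probability tending to one. Now take $\gamma$ large. By the Lipschitz property, setting $e=0$ then changes the joint law of all the outputs by $o(1)$ in total variation, and we do so. In the null case, the output label $Y$ is independent of $Z$.

**Step 2: averaging over the period.** Let $\beta_0$ be a fixed even, Lipschitz, $1$-periodic function with values in $[0,1]$. We require that it vanish within distance $1/40$ of $\mathbb Z$ and equal one at distance $1/20$ or more. Define
$$\Lambda(t)=\sum_{j\ne0}\frac{\ell}{|j|}\,\pi\Big(\frac{\ell t}{j}\Big).$$

**Lemma 4.** *(a) For bounded, compactly supported $F$, we have $\mathbb E_\xi F^\xi=F+F*\Lambda$. The function $\Lambda$ vanishes on $(-1/\ell,1/\ell)$, and $\sup_{\mathbb R}|\Lambda^{(i)}|\le C_i\ell^{i+1}$ for each $i\ge0$.*

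*(b) The function $\mathbb E_\xi\beta_0(t/\xi)$ vanishes for $|t|\le1/(40\ell)$. It is bounded below by a positive constant for $|t|\ge1/(2\ell)$.*

We will take $\beta=\beta_0$ or $\beta\equiv1$. Condition on $S$, and put $M(t)=\mathbb E_\xi\beta(t/\xi)+G(t)+G*\Lambda(t)$. In the planted case the outputs are i.i.d. with a law $Q$. Under $Q$, the density of $Z$ is proportional to $e^{-|z|^2/2}M(u^\top z)\mathbf 1(|z|^2\le4\ell)$, and
$$\mathbb E_Q(Y\mid Z)=\frac12+\frac{\Delta(U)+\Delta*\Lambda(U)}{2M(U)} .$$

Let $P$ be the law with the same distribution of $Z$ and with binary $Y$ satisfying
$$\mathbb E_P(Y\mid Z)=f_0:=\frac12+\frac{\Delta(U)}{2M(U)}.$$
In our constructions $f_0\in[1/4,3/4]$. The function $\Delta*\Lambda$ vanishes for $|t|<1/(2\ell)$, and $M\gtrsim1$ elsewhere. Hence
$$\|\mathbb E_Q(Y\mid Z)-f_0\|^2+\chi^2(Q,P)\lesssim\sup_{\mathbb R}|\Delta*\Lambda|^2.\tag{2}$$

We now choose the ingredients so that, for a covariate $X$ computed from $Z$ and of dimension at most $\ell^3$, the law of $(X,Y)$ under $P$ belongs to the model and
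$$\sup_{\mathbb R}|\Delta*\Lambda|=o(n^{-1/2}),\qquad \operatorname{Var}_P(f_0)\ge\ell^{-O(1)}n^{-\rho}.\tag{3}$$

**Step 3: the construction for (a).** Take $\beta=\beta_0$. The parameters are an integer $k\le\kappa$, a width $w$ and a mass $p$, subject to
$$w\le w_0:=\frac{1}{40\ell\sqrt{k+2}},\qquad p\le \frac{w^{2\omega}}{\ell}.$$
Put $a=c(w^2/\ell)^s$ for a small constant $c$. Let $\chi$ be the symmetric triangular density on $\{|t|\le w/(16(k+1))\}$. With $\delta_t$ denoting a point mass, define
$$\mu_\pm=\sum_{j=1}^{k+1}(\pm1)^{j-1}\binom{k}{j-1}\big(\delta_{w\sqrt j}+\delta_{-w\sqrt j}\big),\qquad G=p\,\mu_+*\chi,\qquad \Delta=ap\,\mu_-*\chi .$$
Since $|\Delta|\le aG$, the weights $\Psi_y$ are nonnegative.

The support of $G$ is a union of disjoint *sheets*, the $j$th of which lies in $\{|t^2/w^2-j|\le1/4\}$. On the $j$th sheet, $M=G$ and $\Delta=(-1)^{j-1}aG$. Off the sheets, $M$ vanishes for $|t|\le1/(40\ell)$, and $M\lesssim1+p\ell\lesssim1$ elsewhere. It follows that $\mathbb EM(U)\asymp1$ for standard normal $U$, and that the sheets have $P$-probability of order $p$. The truncation $|Z|^2\le4\ell$ does not affect these orders. Therefore
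$$\operatorname{Var}_P(f_0)\asymp a^2p .$$

*The model.* Let $X=\operatorname{vec}(ZZ^\top)/(4\ell)$ and $\theta=\operatorname{vec}(uu^\top)$, both padded with zeros to dimension $d=\ell^3$. Then $|X|\le1$, $|\theta|=1$ and $\theta^\top X=U^2/(4\ell)$.

Fix a $C^\infty$ function $g$ that equals

- $1$ on $(-\infty,1]$,
- $(-1)^{j-1}$ on $[j-1/4,\,j+1/4]$, for $j=1,\dots,k+1$,
- $0$ on $[k+2,\infty)$,

and is monotone on each remaining interval. It has $k$ turning points. Because $(k+2)w^2\le(40\ell)^{-2}$, we have $f_0=m(\theta^\top X)$ almost surely, where
$$m(t)=\tfrac12+\tfrac a2\,g(4\ell t/w^2).$$
For small $c$, this link satisfies (A1) with $L=1$, and it satisfies (A2). If $s=3/2$, then also $J(m)\lesssim a(\ell/w^2)^{3/2}=c$, so $J(m)\le1$ for small $c$.

It remains to check (A3). Off the sheets $|U|\ge1/(40\ell)$, so this part of the law of $\theta^\top X$ has density $\lesssim\ell^2$. The sheets contribute total mass $\lesssim p$ and density $\lesssim p\ell/w^2$. Using $\min(1,x)\le x^\omega$, an interval of radius $x$ has probability
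$$\lesssim(\ell^2x)^\omega+p\,(\ell x/w^2)^\omega\lesssim\ell^2x^\omega .$$
So (A3) holds with $H=d$ for large $\ell$.

*The cancellation.* The odd moments of $\mu_-$ vanish by symmetry. Its moment of order $2i$ is a multiple of the $k$th finite difference of $j\mapsto j^i$, which vanishes for $i<k$. Taylor's formula and Lemma 4(a) give
$$\sup_{\mathbb R}|\Delta*\Lambda|\lesssim a\,p\ell\,(w\ell)^{2k}.\tag{4}$$

If $\kappa\le s$, take $k=0$, $w=w_0$ and $p=n^{-1/2}/\ell$. This is allowed because $N\ge5$. The right side of (4) is $an^{-1/2}=o(n^{-1/2})$, and $a^2p\ge\ell^{-O(1)}n^{-1/2}$.

If $\kappa>s$, put $\varepsilon=n^{-1/(2(s+\kappa+\omega))}$ and take $k=\kappa$, $w^2=w_0^2\varepsilon$ and $p=w^{2\omega}/\ell$. The right side of (4) is $\lesssim\ell^{-s}\varepsilon^{s+\omega+\kappa}=o(n^{-1/2})$. Also $a^2p\ge\ell^{-O(1)}\varepsilon^{2s+\omega}=\ell^{-O(1)}n^{-\rho_\kappa}$.

Thus (3) holds in both cases.

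**Step 4: the construction for (b).** Take $\beta\equiv1$ and $G=0$, so that $M\equiv1$. Let $d=\ell$, $X=Z/(2\sqrt\ell)$ and $\theta=u$. Then $X$ has the required law. Put
$$b(t)=(1-t^2)_+^{\kappa+\lceil s\rceil+1},\qquad w=\frac{n^{-1/(2s+2\kappa)}}{40\ell},\qquad a=c\Big(\frac{w}{\sqrt\ell}\Big)^s,\qquad \Delta(t)=a\,b^{(\kappa-1)}(t/w).$$
For small $c$ we have $|\Delta|\le1/2$, so $\Psi_y\ge0$, and the link $m(t)=\frac12+\frac12\Delta(2\sqrt\ell\,t)$ satisfies (A1) with $L=1$. On $(-1,1)$, the derivative $b^{(\kappa)}$ is a positive function times a polynomial of degree $\kappa$. So (A2) holds as well.

Integrating by parts $\kappa-1$ times gives $\sup_{\mathbb R}|\Delta*\Lambda|\lesssim a(w\ell)^\kappa=o(n^{-1/2})$. Finally,
$$\operatorname{Var}_P(f_0)\asymp a^2w\ge\ell^{-O(1)}n^{-(2s+1)/(2s+2\kappa)} .$$
This proves (3).

**Step 5: the test.** Write $\mathsf v=\operatorname{Var}_P(f_0)$. By (3) and $d\le\ell^3$, we can fix $N$ so large that $d^An^{-\varrho}=o(\mathsf v)$ and $n\mathsf v\to\infty$.

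Run the supposed estimator $\tilde f$ on the first $n$ outputs. Split the other outputs into $n^3$ pairs, and average
$$\tfrac12(Y-Y')\{\tilde f(X)-\tilde f(X')\}$$
over the pairs. Given $\tilde f$, this average has mean $\operatorname{Cov}(Y,\tilde f(X))$ and variance at most $n^{-3}$. Declare the planted case if the average exceeds $1/n$.

In the null case the covariance is zero, so the test errs with probability $o(1)$.

Now consider the planted case. If the training sample had law $P^n$, we would have $\|\tilde f-f_0\|^2=o_p(\mathsf v)$. By (2) and (3), $\chi^2(Q,P)=o(1/n)$, so the same is true under $Q^n$. By (2) again, $\|\mathbb E_Q(Y\mid Z)-f_0\|^2=o(\mathsf v)$. Hence
$$\operatorname{Cov}_Q(Y,\tilde f(X))=(1+o_p(1))\,\mathsf v\gg1/n,$$
and the test again errs with probability $o(1)$. It runs in time polynomial in $\ell$, which contradicts (B1). ∎

## 5. Concluding remarks

Since $2s/(2s+1)\ge2/3$, Theorem 4 shows that the one-dimensional rate is out of reach in polynomial time for every $s\ge1$ and every $\kappa$. The hard instances have a dimension that is an arbitrarily small power of $n$, and links that depend on $n$. There is thus no conflict with the asymptotics of [16], where the dimension and the link are fixed.

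Several questions remain. Our estimator is not itself of single index form, and we have not studied estimation of $\theta_0$. The lower bounds use binary responses, whose variance depends on $X$. With homoscedastic errors, second moments carry information, and the exponent may be larger. For Gaussian designs and $\kappa\ge s+1$, our two bounds differ by one turning point. Finally, we have not tried to optimize the powers of $d$ or the running time.

## Appendix A. Proofs of results in Section 3

### A.1. Proof of Lemma 1

The function $q_i(\cdot\mid x)$ depends only on the past, and $X_i$ is independent of the past. The first claim therefore follows from Jensen's inequality.

For every $y\in[0,1]$ and every $x$, the choice of $q_i$ ensures that
$$\sum_vq_i(v\mid x)\,(y-v)\,G_i(v,x)\le\frac1n\sum_\alpha W_{\alpha,i}.$$
In the two boundary cases, the left side is nonpositive. In the remaining case it equals $n^{-1}q_i(v+1/n\mid x)\,|G_i(v+1/n,x)|$, and $|G_i|\le\sum_\alpha W_{\alpha,i}$. The total weight increases in round $i$ by $\frac12(Y_i-V_i)G_i(V_i,X_i)$. Hence
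$$\mathbb E\sum_\alpha W_{\alpha,n+1}\le6n^3\Big(1+\frac1{2n}\Big)^n\le10n^3 .$$

Fix $\alpha=(I,k,\lambda)$ with $k=\kappa+1$. Write $y_i=Y_i-V_i$ and $g_i=g_{\alpha,i}(X_i)$, and let $\sum'$ denote summation over those $i$ with $V_i\in I$. We have $\log(1+x)\ge x-x^2$ for $|x|\le1/2$, and $|y_i|\le1$. So by Jensen's inequality,
$$\mathbb E{\sum}'(2y_ig_i-g_i^2)\le4\,\mathbb E\log W_{\alpha,n+1}\le4\log(10n^3).\tag{5}$$

Let $\phi$ be the monomial feature map of the kernel $(1+x_1^\top x_2)^k$. Its dimension is $\binom{d+k}{k}$, and $|\phi|^2\le2^k$ on the unit ball. Before truncation, $g_i$ is the Vovk–Azoury–Warmuth prediction. For any sequence of features $\phi_i$, any labels in $[-1,1]$ and any vector $c$, these predictions satisfy [1, 23]
$${\sum}'(y_i-g_i)^2\le{\sum}'(y_i-c^\top\phi_i)^2+\lambda|c|^2+\log\det\Big(\mathbb I+\lambda^{-1}{\sum}'\phi_i\phi_i^\top\Big).\tag{6}$$
Truncation only reduces the left side. The last term is at most $2^k$ if $\lambda=n$, and is $\lesssim d^k\log n$ if $\lambda=1$.

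If $p(t)=\sum_jp_jt^j$, then $p(\theta^\top x)=c^\top\phi(x)$ with
$$|c|^2=\sum_jp_j^2\Big/\binom kj\lesssim\|p\|_\infty^2 .$$
Combine (5) and (6) and take expectations. Given $X_i$ and the past, $V_i$ is independent of $Y_i$. So in the term linear in $y_i$ we may replace $Y_i$ by $f_0(X_i)$. Using $2|f_0-m\circ\theta|\,|p|\le(f_0-m\circ\theta)^2+p^2$, we obtain
$$2\int_Irp\,d\nu\le2\|p\|_I^2+C\frac\lambda n\|p\|_\infty^2+C\eta^2 .$$
Here $\eta$ is the first choice in the lemma if $\lambda=n$, and the second if $\lambda=1$. Apply this to real multiples of $p$ and optimize over the multiple. The result is (1) with $\zeta=\sqrt{\lambda/n}$. ∎

### A.2. Proof of Lemma 2

We first extend (1) to polynomials whose roots move with $v$. Let $|c|\le1$, $0<h\le2$ and $k\le\kappa+1$, and let $y_1,\dots,y_k:I\to[c-h,c+h]$ be monotone. Put
$$R(t,v)=\prod_{i=1}^k\{t-y_i(v)\},\qquad\Omega(t)=(|t-c|+h)^k .$$
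We claim that
$$\Big|\int_IrR\,d\nu\Big|\lesssim\eta\,(\|\Omega\|_I+\zeta).\tag{7}$$

Let $v_1<v_2<\cdots$ be the grid points in $I$. For $v$ among them,
$$R(t,v)=R(t,v_1)+\sum_{j\ge2}\mathbf 1(v\ge v_j)\,\{R(t,v_j)-R(t,v_{j-1})\}.$$
The first polynomial is bounded in absolute value by $\Omega$. The $j$th difference is bounded by $\Omega\,h^{-1}\sum_i|y_i(v_j)-y_i(v_{j-1})|$. By monotonicity, these multipliers of $\Omega$ sum to at most $2k$. Applying (1) to each term proves (7).

**Part (a).** The values $m(\tau_i)$ divide the line into at most $\kappa+3$ open intervals, which together cover $\mathcal V$. Fix one of them, $I$. On $I$, the set of crossing pieces and the sign $\sigma$ of $r(1,v)$ are constant. The crossing points $z_1(v)<\dots<z_k(v)$ are monotone in $v$, and
$$r(t,v)\cdot\sigma\prod_{i=1}^k\{t-z_i(v)\}\ge0\qquad\text{for all }t .$$
Thus (7), with $c=0$ and $h=1$, gives $\int_I|r|\prod_i|t-z_i|\,d\nu\lesssim\eta$. This proves (a). It also proves (b) on every $I$ with $k\le\kappa$.

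**Part (b).** It remains to treat an interval $I$ on which all $\kappa+1$ pieces cross. We move the two outer roots outwards, until the residual is appreciable.

Let $z_+(v)$ be the smallest $t\in[z_{\kappa+1}(v),1]$ with $|r(t,v)|(t-\tau_\kappa)\ge\eta$, and let $z_+(v)=1$ if there is no such $t$. Equivalently, it is the first $t\ge\tau_\kappa$ with $\sigma\{m(t)-v\}(t-\tau_\kappa)\ge\eta$, capped at $1$. So $z_+$ is monotone in $v$. Since $|r|$ is continuous and nondecreasing on $[z_{\kappa+1},1]$,
$$|r|\,(z_+-\tau_\kappa)\le\eta\ \text{ on }[z_{\kappa+1},z_+],\qquad |r|\,(z_+-\tau_\kappa)\ge\eta\ \text{ on }(z_+,1].\tag{8}$$
Define $z_-(v)\in[-1,z_1(v)]$ symmetrically, using $|r(t,v)|(\tau_1-t)$. It satisfies the mirror image of (8).

Put $h(v)=\max\{z_+(v)-\tau_1,\ \tau_1-z_-(v)\}$. If $z_+<1$ or $z_->-1$, then $h(v)\ge\eta/2$ because $|r|\le2$. Otherwise $h(v)\ge1$. In all cases $\eta/2\le h(v)\le2$.

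As a maximum of two monotone functions, $h(\cdot)$ has sublevel sets that are intervals. So $I$ splits into $O(\log(e/\eta))$ intervals $I'$, on each of which $h/2<h(v)\le h$ for a dyadic number $h\in[\eta/2,2]$. It suffices to prove that $\int_{I'}|r|\,\Pi_\kappa\,d\nu\lesssim\eta$.

Define
$$R_+=\sigma(t-z_+)\prod_{i=1}^{\kappa}(t-z_i),\qquad R_-=\sigma(t-z_-)\prod_{i=2}^{\kappa+1}(t-z_i),\qquad \Sigma=\int_{I'}|r|\,(|R_+|+|R_-|)\,d\nu .$$
All these roots lie in $[\tau_1-h,\tau_1+h]$. The product $rR_+$ can be negative only for $t\in[z_{\kappa+1},z_+]$. There, (8) gives $|rR_+|\le\eta(2h)^\kappa\lesssim\eta h$, where we use $\kappa\ge1$. The same bound holds for the negative part of $rR_-$. By (7), with $\Omega=(|t-\tau_1|+h)^{\kappa+1}$, and because $\zeta\le\eta\le2h$,
$$\Sigma\lesssim\eta h+\eta\|\Omega\|_{I'} .$$

If $|t-\tau_1|\le2h$, then $\Omega\lesssim h$. If $|t-\tau_1|>2h$, then $\Omega\lesssim|R_+|$ and $t\notin[z_-,z_+]$. In that case (8) or its mirror image gives $|r|\ge\eta/h$. Since $\Omega\lesssim1$, we get $\Omega^2\lesssim(h/\eta)|rR_+|$. Consequently $\|\Omega\|_{I'}^2\lesssim h^2+h\Sigma/\eta$, and so
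$$\Sigma\lesssim\eta h+\sqrt{\eta h\Sigma},\qquad\text{which implies}\qquad\Sigma\lesssim\eta h .$$

Finally, $z_+-z_-\ge h/2$, so every $t$ is at distance at least $h/4$ from one of $z_+$ and $z_-$. Hence $|R_+|+|R_-|\ge h\Pi_\kappa/4$. Dividing the bound on $\Sigma$ by $h$ completes the proof. ∎

### A.3. Proof of Lemma 3

When $\kappa\ge1$, let $D(t)$ be the distance from $t$ to $\{\tau_1,\dots,\tau_\kappa\}$. We first prove the pointwise bounds
$$|r|\lesssim L\,\Pi_j^{\min(1,s/j)},\qquad\text{and, if } j>s,\qquad |r|\,D^{j-s}\lesssim L\,\Pi_j .\tag{9}$$
Note that $j>s$ forces $\kappa\ge1$.

Fix $(t,v)$ with $r(t,v)\ne0$. Let $y_1,\dots,y_k$, with $k\le j$, be the crossing points entering $\Pi_j$. Order them so that the distances $d_i=|t-y_i|\le2$ are nondecreasing. Square brackets denote divided differences of $r(\cdot,v)$.

If $k\le\bar s$, then $|r|=|r[t,y_1,\dots,y_k]|\,\Pi_j\le2L\Pi_j$. This gives (9), because $\Pi_j$ and $D$ are bounded.

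If $k>\bar s$, then $r[y_1,\dots,y_{\bar s+1}]=0$. This divided difference and $r[t,y_1,\dots,y_{\bar s}]$ are values of $r^{(\bar s)}/\bar s!$ at points within distance $d_{\bar s+1}$ of $t$. So (A1) gives
$$|r|\lesssim L\,d_1\cdots d_{\bar s}\,d_{\bar s+1}^{\,s-\bar s}.\tag{10}$$
The exponents in (10) are nonincreasing and sum to $s\le k$. By Chebyshev's sum inequality applied to $\log d_i$, the product is at most $\Pi_j^{s/k}\lesssim\Pi_j^{s/j}$. This is the first bound in (9).

Some $\tau_i$ lies between any two crossing points, so $d_i\ge D$ for $i\ge2$. Since $s\ge1$, the distance $d_1$ has exponent one in (10). Hence the ratio of $\Pi_j$ to the product in (10) is at least $D^{k-s}\gtrsim D^{j-s}$. This is the second bound.

We may assume $\varepsilon\le1$. If $j\le s$, then (9) gives $\int r^2d\nu\lesssim L\varepsilon$, as required.

Suppose that $j>s$, and put $w=\varepsilon^{1/(s+j+\omega)}$. The second bound in (9) gives
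$$\int_{D\ge w}r^2\,d\nu\lesssim L\varepsilon\, w^{s-j}=Lw^{2s+\omega}.$$
The first bound gives $\int|r|^{1+j/s}d\nu\lesssim L^{j/s}\varepsilon$, and (A3) gives $\nu(D<w)\le\kappa Hw^\omega$. By Hölder's inequality,
$$\int_{D<w}r^2\,d\nu\lesssim(L^{j/s}\varepsilon)^{2s/(s+j)}\,(Hw^\omega)^{(j-s)/(j+s)}\le L^2H\,w^{2s+\omega}.$$
Since $w^{2s+\omega}=\varepsilon^{2\rho_j}$, the lemma follows. ∎

## Appendix B. Proof of Lemma 4

**(a)** For $j\neq0$, the variable $j\xi$ has density $\ell|j|^{-1}\pi(\ell t/j)$. Summing over $j$ gives the identity. At a given $t$, the only terms that contribute to $\Lambda$ or its derivatives have $j$ of the same sign as $t$ and $\ell|t|/2\le|j|\le\ell|t|$. There are no such terms if $|t|<1/\ell$. The sum of $1/|j|$ over them is always at most $2$. The $i$th derivative of the $j$th term is bounded by $\ell^{i+1}|j|^{-1}\sup|\pi^{(i)}|$, which gives the stated bound.

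**(b)** If $|t|\le1/(40\ell)$, then $|t/\xi|\le1/40$, so $\beta_0(t/\xi)=0$.

Now let $|t|\ge1/(2\ell)$. As $\ell\xi$ runs over $[1.1,1.9]$, where $\pi$ is bounded below, $|t|/\xi$ sweeps an interval of length at least $1/6$. The derivative of this map varies by at most a constant factor. The set $\{\beta_0<1\}$ has measure at most $1/10$ in every unit interval. So $\beta_0=1$ on at least a third of the interval swept, and the lower bound follows. ∎
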